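# Effective cycles and the Chern classes of the Hodge bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** I determine which Chern classes $\lambda_i$ of the Hodge bundle on the moduli space $\mathcal A_g$ of complex principally polarized abelian varieties are cohomology classes of effective cycles. In positive characteristic they all are. Over $\mathbb C$, of the non-zero classes $\lambda_1,\dots,\lambda_{g-1}$, only $\lambda_1$, $\lambda_2$ and $\lambda_{g-1}$ are, and for $g\ge4$ the last can only be represented by special cycles. I also show that, for $g\ge 5$, a Newton stratum lifts to characteristic $0$ exactly when its codimension is at most $2$.

## 1. Introduction

In this article, I study whether the Chern classes of the Hodge bundle on $\mathcal A_g$ have effective representatives in characteristic $0$, and whether their known representatives in characteristic $p$ can be lifted. I answer the first question in cohomology, and the second for every $p$-rank stratum.

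### 1.1. Effective representatives in positive characteristic

Let $g\ge2$, let $\mathbb E$ be the Hodge bundle on $\mathcal A_g$, and set $\lambda_i=c_i(\mathbb E)$. With rational coefficients, $\lambda_g$ vanishes and $\lambda_1,\dots,\lambda_{g-1}$ do not. A class is **effective** if it is a non-negative rational combination of classes of subvarieties.

In characteristic $p$, let $V_f$ be the locus of abelian varieties of $p$-rank at most $f$. It has pure codimension $g-f$, and Ekedahl and van der Geer [vdG], [EG2, §12] showed that
$$[V_{g-i}]=(p-1)(p^2-1)\cdots(p^i-1)\,\lambda_i .$$
So every $\lambda_i$ is effective in every positive characteristic. See [CG] for conjectural extensions to other Shimura varieties.

Much less was known over $\mathbb C$. The classes $\lambda_1$ and $\lambda_2=\lambda_1^2/2$ are effective because $\lambda_1$ is ample. Ekedahl and van der Geer raised the question for the top class in [EG1]. Van der Geer and Looijenga [GL, Remark 2.3] point out that, already for $\lambda_3$, one cannot have an effective representative meeting the boundary properly.

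### 1.2. Effective representatives in characteristic zero: The main theorem

For $d\ge1$, consider the moduli space of homomorphisms $E\to A$ from an elliptic curve under which the polarization pulls back to one of degree $d$. Its pushforward to $\mathcal A_g$ is an effective special cycle $\mathrm{NL}_d$ of codimension $g-1$.

**Theorem A.** *Let $1\le i\le g-1$. The class $\lambda_i\in H^{2i}(\mathcal A_{g,\mathbb C},\mathbb Q)$ is effective if and only if $i\in\{1,2,g-1\}$. If $g\ge4$, every component of an effective cycle with class $\lambda_{g-1}$ is a component of some $\mathrm{NL}_d$.*

*Remark 1.*

(A) No condition is imposed at the boundary. For $3\le i\le g-2$, it follows that $\lambda_i$ is not effective in the Chow ring of $\mathcal A_g$, of a level cover, or of a toroidal compactification.

(B) Every $\lambda_i$ is nevertheless a limit of effective tautological classes (Proposition 4.4). So the cone of such classes is not closed in codimensions $3,\dots,g-2$.

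(C) The effectivity of $\lambda_{g-1}$ rests on the modularity of the generating series of the $\mathrm{NL}_d$. This was conjectured by Greer and Lian, and proved in cohomology by García–Greer–Iribar López [GGI] and by Yao [Ya].

### 1.3. Lifting Newton strata

Let $k$ be algebraically closed of characteristic $p$, and let $V\subset\mathcal A_{g,k}$ be closed. Say that $V$ **lifts** if it is the support of the special fiber of a closed $R$-flat substack of $\mathcal A_{g,R}$, for some complete discrete valuation ring $R$ of characteristic $0$ with residue field $k$. Any ramification and any multiplicities are allowed.

Keel and Sadun [KS] proved Oort's conjecture that, for $g\ge3$, there is no complete subvariety of codimension $g$ in $\mathcal A_{g,\mathbb C}$. Hence $V_0$ does not lift. This says nothing about the strata of positive $p$-rank, which are not complete.

**Theorem B.** *For every prime $p$:*

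1. *The stratum $V_f$ lifts if and only if $f\ge g-2$.*
2. *If $g\ge5$, a closed Newton stratum lifts if and only if its codimension is at most $2$.*

### 1.4. The role of functional transcendence

The $\lambda_i$ satisfy the relations of the cohomology of the Lagrangian Grassmannian. So each subset $\mu\subset\{1,\dots,g\}$ gives a **Schubert class** $\lambda_\mu$ of degree $|\mu|=\sum_{j\in\mu}j$, with $\lambda_{\{i\}}=\lambda_i$. Both theorems come from the following strict positivity statement.

**Theorem C.** *Let $Z\subset\mathcal A_{g,\mathbb C}$ be an irreducible closed subvariety, with closure $\overline Z$ in a toroidal compactification. Then $\int_{\overline Z}\lambda_\mu\ge0$ whenever $|\mu|=\dim Z$. If $Z$ lies in no proper special subvariety, all of these inequalities are strict.*

The proof joins two known ideas. The first is that a vanishing Chern number forces a semipositive form to vanish at every point. This is how Keel and Sadun argue, and Tayou and Tholozan [TT] describe such forms through the compact dual. The second is that the Ax–Schanuel theorem forces general translates to meet a subvariety in the expected dimension. It appears in work of Eterović–Scanlon [ES] and Khelifa–Urbanik [KU], and is applied to complete subvarieties of $\mathcal A_g$ in [GMST].

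For Theorem A, one adds that there are no special subvarieties of small codimension. For Theorem B, one adds a vanishing result for semi-abelian schemes of bounded toric rank.

### 1.5. What is not settled here

(A) I do not decide whether $\lambda_{g-1}$ is effective in the Chow ring. By Theorem A, for $g\ge4$ this requires a rational equivalence between $\lambda_{g-1}$ and a combination of special cycles.

(B) The question of [EG1] about $\lambda_g$ concerns a compactification, and Theorem A does not address it.

(C) For $g\le4$, the arguments leave two Newton strata undecided, namely those of codimension $4$ in $\mathcal A_3$ and $\mathcal A_4$.

### 1.6. Structure of the paper

Section 2 sets up the Schubert classes and proves the vanishing result. Theorems C, A and B are proved in Sections 3, 4 and 5, respectively.

## Notation and conventions

1. Cohomology and Chow groups have rational coefficients, and $n=g(g+1)/2$.
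2. $\mathcal A$ is a geometrically connected moduli scheme with full level $N\ge3$ structure, with $p\nmid N$ in Section 5. By finite pullback and pushforward, it is enough to prove the theorems for $\mathcal A$.
3. $\mathcal A^*$ is the minimal compactification. Its boundary has codimension $g$, and $\det\mathbb E$ extends to an ample line bundle on it.
4. $\overline{\mathcal A}$ is a smooth projective toroidal compactification. It carries a semi-abelian scheme, and hence an extension of $\mathbb E$. Both compactifications exist over $\mathbb Z[1/N,\zeta_N]$; see [FC].
5. A point or an irreducible subvariety of $\mathcal A_{\mathbb C}$ is **Hodge generic** if it lies in no proper special subvariety.

The base field is $\mathbb C$, except in Lemma 2.3 and Section 5.

## 2. Schubert classes

**2.1.** Let $H=\mathbb Q^{2g}$ with its standard symplectic form, and let $G=\mathrm{Sp}_{2g}$. Let $\check D$ be the Lagrangian Grassmannian of $H_{\mathbb C}$, with tautological subbundle $\mathcal S$. We will need the following facts from Schubert calculus [Pr].

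- The Schubert varieties $X_\mu$ are indexed by subsets $\mu\subset\{1,\dots,g\}$, and $X_\mu$ has codimension $|\mu|$.
- Their classes form a basis of $H^*(\check D)$, and effective classes have non-negative coordinates in this basis. The class dual to $[X_\mu]$ is $[X_{\mu^c}]$, where $\mu^c$ is the complement of $\mu$.
- The classes $[X_{\{i\}}]=c_i(\mathcal S^\vee)$ generate the ring.
- If $g\in\mu$, then $[X_\mu]$ is divisible by $c_g(\mathcal S^\vee)$. Also, $\prod_{j\ge i}c_j(\mathcal S^\vee)=[X_{\{i,\dots,g\}}]$.

Choose weighted homogeneous polynomials $Q_\mu(x_1,\dots,x_g)$ expressing $[X_\mu]$ in the $c_i(\mathcal S^\vee)$. Take $Q_{\{i\}}=x_i$, and take $Q_\mu$ divisible by $x_g$ when $g\in\mu$. Set $\lambda_\mu=Q_\mu(\lambda_1,\dots,\lambda_g)$.

**2.2.** Let $D\subset\check D$ be the Siegel space and $\pi:D\to\mathcal A$ the uniformization, so that $\pi^*\mathbb E=\mathcal S|_D$. Write $\omega_i$ for the Chern forms of the Hodge metric. They are $G(\mathbb R)$-invariant. For a subvariety $Z\subset\mathcal A$ and a polynomial $Q$ of weighted degree $\dim Z$, we have
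$$\int_{\overline Z}Q(\lambda_1,\dots,\lambda_g)=\int_{Z}Q(\omega_1,\dots,\omega_g).\tag{2.2.1}$$
This is Mumford's theorem [Mu], applied on a log resolution of $\overline Z$ in the form given in [Ko, §5].

Fix $o\in D$, corresponding to $H_{\mathbb C}=F\oplus\overline F$. The Hodge metric comes from the Hermitian form $|x|^2-|y|^2$ on this sum. The form $|x|^2+|y|^2$ defines a maximal compact subgroup $U\subset G(\mathbb C)$ and a $U$-invariant metric on $\mathcal S$. The group $U$ acts transitively on $\check D$. The stabilizer of $o$, in either $U$ or $G(\mathbb R)$, is the unitary group $\mathrm U(g)$ of $F$.

The Lagrangians near $o$ are graphs of symmetric matrices $t$. The two metrics on $\mathcal S$ have Gram matrices $1-t^*t$ and $1+t^*t$, so their curvatures at $o$ are opposite. Therefore $\omega_i$ agrees at $o$ with the $U$-invariant Chern form of $\mathcal S^\vee$.

Each cohomology class on the compact symmetric space $\check D$ contains exactly one invariant form. This has three consequences.

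1. The number (2.2.1) depends only on the class that $Q$ defines in $H^*(\check D)$.
2. The form $\omega_\mu=Q_\mu(\omega_1,\dots,\omega_g)$ agrees at $o$ with the Haar average $\int_U[uX_\mu]\,du$ of the currents of integration.
3. There is a constant $\kappa>0$ such that, when $|\mu|=|\nu|$,
$$\int_{\overline{\mathcal A}}\lambda_\mu\lambda_{\nu^c}=\kappa\,\delta_{\mu\nu}.\tag{2.2.2}$$

The first part of the next lemma is well known. It underlies the tautological projection of [CMOP].

**Lemma 2.3.** *Let $Y$ be a variety over an algebraically closed field, carrying a semi-abelian scheme of relative dimension $g$. The following hold in $\mathrm{CH}_*(Y)$.*

1. *If every fiber has positive toric rank, then $\lambda_g\cap[Y]=0$.*
2. *If $i\ge1$ and every fiber has toric rank at most $g-i$, then $\lambda_i\lambda_{i+1}\cdots\lambda_g\cap[Y]=0$.*

*Proof.* For (1), pass to a finite normal cover over which the generic fiber contains $\mathbb G_m$. This subgroup extends to a closed subtorus [FC, I.2.9]. So $\mathbb E$ has a trivial quotient of rank $1$, and its top Chern class vanishes.

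For (2), let $Y_s$ be the closed locus where the toric rank is at least $s$. I claim that, for $s<g$, the operator $\lambda_{g-s}$ kills $\mathrm{CH}_*(Y_s\smallsetminus Y_{s+1})$.

Over this locus, the semi-abelian scheme is an extension of an abelian scheme of dimension $g-s$ by a torus [FC, I.2.11]. Given a subvariety, pass to a smooth quasi-projective alteration over which the torus splits. There $\lambda_{g-s}$ is the top Chern class of the Hodge bundle of an abelian scheme, which vanishes by Grothendieck–Riemann–Roch [vdG]. This proves the claim.

By the localization sequence, $\lambda_{g-s}$ carries $\mathrm{CH}_*(Y_s)$ into the image of $\mathrm{CH}_*(Y_{s+1})$. Apply this for $s=0,\dots,g-i$, and use that $Y_{g-i+1}$ is empty. $\square$

**Corollary 2.4.** *Let $Z$ be a cycle of codimension $c\le g-1$ on $\mathcal A$, with class $\sum_{|\mu|=c}b_\mu\lambda_\mu$ in $H^{2c}(\mathcal A)$. Then, whenever $|\nu|=c$,*
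$$\int_{\overline Z}\lambda_{\nu^c}=\kappa\, b_\nu .$$

*Proof.* The class $[\overline Z]-\sum b_\mu\lambda_\mu$ restricts to zero on $\mathcal A$. By [De, 8.2.8], it is a sum of Gysin images from resolutions of the boundary divisors. Lemma 2.3(1) shows that it is killed by $\lambda_g$. Since $c<g$, we have $g\in\nu^c$, so it is also killed by $\lambda_{\nu^c}$. Now use (2.2.2). $\square$

Taking $Z=0$ shows that the $\lambda_\mu$ with $|\mu|\le g-1$ are linearly independent in $H^*(\mathcal A)$.

## 3. Hodge generic subvarieties

**Lemma 3.1.** *Let $z\in D$, and let $T\subset T_zD$ be a complex subspace of dimension $|\mu|$. Then $\omega_\mu|_T\ge0$. The inequality is strict if some $G(\mathbb C)$-translate of $X_\mu$ passes through $z$, is smooth there, and is transverse to $T$.*

*Proof.* By $G(\mathbb R)$-invariance we may take $z=o$. Let $\widetilde X\to X_\mu$ be a resolution that is an isomorphism over the smooth locus. The map
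$$a:U\times\widetilde X\to\check D,\qquad (u,x)\mapsto ux$$
is a proper submersion, and $\int_U[uX_\mu]\,du$ is the integral of the volume form $du$ along its fibers.

So $\omega_\mu|_T$ is an integral over $a^{-1}(o)$. The integrand at $(u,x)$ is the Jacobian of the projection
$$da^{-1}(T)\to T_uU,$$
a map between real vector spaces of equal dimension. Its kernel consists of the $\xi\in T_x\widetilde X$ with $u\xi\in T$. Thus the Jacobian is non-zero exactly when $u\widetilde X$ is transverse to $T$ at $x$. Its sign is then the local intersection number of two complex subspaces, which is $+1$. This proves the inequality, and shows that it is strict as soon as some $U$-translate of $X_\mu$ is smooth and transverse to $T$ at $o$.

Suppose that $\gamma X_\mu$ is smooth and transverse to $T$ at $o$, with $\gamma\in G(\mathbb C)$. Choose $u\in U$ with $u\gamma^{-1}o=o$. The stabilizer of $o$ in $G(\mathbb C)$ acts on $T_o\check D$ through $\mathrm{GL}_g(\mathbb C)$. The elements of $\mathrm{GL}_g(\mathbb C)$ that make $T_o(uX_\mu)$ transverse to $T$ therefore form a non-empty Zariski open set. This set meets the Zariski dense subgroup $\mathrm U(g)$, which gives the required $U$-translate. $\square$

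**3.2.** We will use the Ax–Schanuel theorem of Mok, Pila and Tsimerman [MPT, Theorem 1.1] in the following form.

> Let $X\subset\check D$ and $Z\subset\mathcal A$ be irreducible algebraic subvarieties, and let $C$ be an irreducible analytic component of $X\cap\pi^{-1}(Z)$. If $\dim C>\dim X+\dim Z-n$, then $\pi(C)$ lies in a proper weakly special subvariety.

Since $G$ is almost simple, a proper weakly special subvariety of positive dimension contains no Hodge generic point. The next proposition is a version of the argument of [ES] and [KU].

**Proposition 3.3.** *Let $Z\subset\mathcal A$ be Hodge generic, and let $X\subset\check D$ be an irreducible subvariety of codimension $\dim Z$. Then some $G(\mathbb C)$-translate of $X$ meets $\pi^{-1}(Z)$ transversely at a point where both are smooth.*

*Proof.* Let $M$ be the smooth locus of $\pi^{-1}(Z)$, and set
$$I=\{(\gamma,z)\in G(\mathbb C)\times M:\ \gamma^{-1}z\in X^{\mathrm{sm}}\}.$$
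As $G(\mathbb C)$ acts transitively, $I$ is a non-empty complex manifold and $I\to M$ is a submersion.

The differential of the other projection $I\to G(\mathbb C)$ has kernel $T_zM\cap T_z(\gamma X)$. If the proposition fails, this kernel is everywhere non-zero. On the open set $I^\circ$ where the differential has maximal rank, the fibers are then manifolds of positive dimension.

The image of $I^\circ$ in $M$ is open. The points of $Z$ that are not Hodge generic lie in a countable union of proper subvarieties. So there is $(\gamma,z)\in I^\circ$ with $\pi(z)$ Hodge generic. Now $\gamma X\cap\pi^{-1}(Z)$ has a component of positive dimension through $z$, while $\dim X+\dim Z-n=0$. This contradicts (3.2). $\square$

*Proof of Theorem C.* By (2.2.1), the number in question is $\int_Z\omega_\mu$. Lemma 3.1 shows that the integrand is non-negative. If $Z$ is Hodge generic, then Proposition 3.3 with $X=X_\mu$, followed by Lemma 3.1, shows that the integrand is positive somewhere. $\square$

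## 4. Effective representatives

We first need to know that special subvarieties have large codimension. This is surely known, but there is a short proof that avoids classification.

**Lemma 4.1.** *Let $g\ge3$, and let $S\subsetneq\mathcal A$ be a special subvariety of codimension at most $g-1$. Then $S$ has codimension exactly $g-1$ and is a component of some $\mathrm{NL}_d$.*

*Proof.* Give $H$ the Hodge structure of a very general point of $S$, and let $\mathfrak h$ be the complexified Lie algebra of its Hodge group. Identify $\mathfrak{sp}(H_{\mathbb C})$ with $\mathrm{Sym}^2H_{\mathbb C}$, so that
$$[v^2,w^2]=4\langle v,w\rangle\,vw .$$
Since $\mathfrak h$ acts faithfully and semisimply, it has no non-zero ideal consisting of nilpotent endomorphisms.

The tangent space of $S$ is $\mathfrak h^{-1,1}\subset\mathrm{Sym}^2H^{-1,0}$. It has codimension at most $g-1$, so its projectivization meets the Veronese variety. Thus $v^2\in\mathfrak h$ for some $v\neq0$. Let $O$ be the orbit of $v$ under the complexified Hodge group, which is connected, and let $H_1$ be the span of $O$.

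The symplectic form cannot vanish on $H_1$, for then the $w^2$ with $w\in O$ would span an ideal of nilpotent endomorphisms. So $\langle w,w'\rangle\ne0$ on a dense subset of the irreducible variety $O\times O$. The commutator formula gives $ww'\in\mathfrak h$ on this subset, and hence on all of $O\times O$. Therefore $\mathrm{Sym}^2H_1\subset\mathfrak h$.

If $H_0$ is the radical of $H_1$, then $\mathrm{Sym}^2H_0$ is an ideal of nilpotent endomorphisms. So $H_1$ is non-degenerate, say of dimension $2r$. We have $r<g$ because $S\neq\mathcal A$.

Now $\mathfrak h\subset\mathfrak{sp}(H_1)\oplus\mathfrak{sp}(H_1^\perp)$, and both $H_1$ and $H_1^\perp$ are stable under the Hodge cocharacter. This gives
$$\operatorname{codim}S\ge r(g-r)\ge g-1 .$$
Equality must hold throughout. Hence $r\in\{1,g-1\}$, and $\mathfrak h$ contains the parts of type $(-1,1)$ and $(1,-1)$ of $\mathfrak{sp}(H_1)\oplus\mathfrak{sp}(H_1^\perp)$. These parts generate that Lie algebra.

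So $H_{\mathbb C}$ is the sum of two irreducible $\mathfrak h$-modules, of distinct dimensions $2$ and $2g-2$. Each is then stable under $\operatorname{Aut}(\mathbb C)$, and so is defined over $\mathbb Q$. Thus the very general abelian variety on $S$ contains an elliptic curve. It follows that $S$ lies in some $\mathrm{NL}_d$, and it is a component for dimension reasons. $\square$

**Theorem 4.2.** *Let $g\ge3$, and let $Z$ be a non-zero effective cycle of codimension $c\le g-1$ on $\mathcal A$, with cohomology class $\sum_{|\mu|=c}b_\mu\lambda_\mu$. Then one of the following holds:*

1. *Every $b_\mu$ is strictly positive.*
2. *We have $c=g-1$, and every component of $Z$ is a component of some $\mathrm{NL}_d$.*

*Proof.* Write $Z=\sum m_jZ_j$ with $m_j>0$. Corollary 2.4 gives
$$\kappa\, b_\mu=\sum_jm_j\int_{\overline Z_j}\lambda_{\mu^c}.$$
If some $Z_j$ is Hodge generic, Theorem C gives (1). Otherwise each $Z_j$ lies in a proper special subvariety, and Lemma 4.1 gives (2). $\square$

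**Proposition 4.3.** *The class $\lambda_{g-1}\in H^{2g-2}(\mathcal A_g)$ is a non-negative rational combination of the $[\mathrm{NL}_d]$.*

*Proof.* By [GGI] and [Ya], the series
$$\frac{(-1)^g}{24}\lambda_{g-1}+\sum_{d\ge1}[\mathrm{NL}_d]\,q^d$$
is a modular form of weight $2g$ for $\mathrm{SL}_2(\mathbb Z)$, with values in $H^{2g-2}(\mathcal A_g)$. Its constant term is the virtual contribution of the zero homomorphism.

View the Fourier coefficients $a_d$, for $d\ge1$, as linear forms on the space of real cusp forms of weight $2g$. I claim that $0$ lies in their convex hull. If not, a separating hyperplane gives a non-zero cusp form $f$ with every $a_d(f)\ge0$. Then $f(iy)$ is a positive decreasing function of $y$. But it tends to $0$ as $y\to0$, by modularity, which is absurd.

So there are finitely many $m_d\ge0$, not all zero, such that $\sum m_da_d$ vanishes on cusp forms. These are rational linear conditions, so the $m_d$ can be taken rational. Every modular form is the sum of a cusp form and its constant term times
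$$E_{2g}=1+(-1)^g\frac{4g}{|B_{2g}|}\sum_{d\ge1}\sigma_{2g-1}(d)q^d .$$
Applying $\sum m_da_d$ to the series above gives
$$\sum_dm_d[\mathrm{NL}_d]=\frac{g}{6|B_{2g}|}\Big(\sum_dm_d\,\sigma_{2g-1}(d)\Big)\lambda_{g-1},$$
and the coefficient on the right is positive. $\square$

*Proof of Theorem A.* The classes $\lambda_1$ and $\lambda_2=\lambda_1^2/2$ are effective by ampleness, and $\lambda_{g-1}$ is effective by Proposition 4.3.

Suppose that $3\le i\le g-1$ and that $Z$ is an effective cycle with class $\lambda_i$. It is non-zero, since $\lambda_i\ne0$. The subset $\{1,i-1\}$ has sum $i$ and differs from $\{i\}$, so $b_{\{1,i-1\}}=0$. Therefore the second alternative of Theorem 4.2 holds. $\square$

The next result justifies Remark 1(B).

**Proposition 4.4.** *For $1\le i\le g-1$ and every rational $\epsilon>0$, the class*
$$\lambda_i+\sum_{j=1}^{i}\binom{g-1+i}{j}\epsilon^j\lambda_1^j\lambda_{i-j}$$
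*is effective in $\mathrm{CH}^i(\mathcal A)$.*

*Proof.* Let $\rho:\mathbb P(\mathbb E)\to\overline{\mathcal A}$ be the bundle of rank one quotients, and let $\xi=c_1(\mathcal O(1))$. The relation $c(\mathbb E)c(\mathbb E^\vee)=1$ from [vdG] gives $\rho_*\xi^{g-1+j}=\lambda_j$ on $\mathcal A$.

The bundle $\mathbb E$ is nef on $\overline{\mathcal A}$, by the semipositivity theorem of Fujita and Kawamata. There is also an ample $\mathbb Q$-divisor $L$ on $\overline{\mathcal A}$ that differs from $\lambda_1$ by boundary divisors [FC, V.5]. So $\xi+\epsilon\rho^*L$ is ample, and $\rho_*(\xi+\epsilon\rho^*L)^{g-1+i}$ is effective. Its restriction to $\mathcal A$ is the class in the statement. $\square$

## 5. Lifts of Newton strata

**5.1.** Suppose that $V\subset\mathcal A_k$ lifts over $R$, with fraction field $K$, and let $V'$ be an irreducible component of $V$. After a finite extension of $R$, some reduced irreducible component $\mathcal Z$ of the lift contains $V'$ and has geometrically irreducible generic fiber. By flatness, this generic fiber has the same dimension as $V'$.

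The variety $\mathcal Z_{\overline K}$ descends to a countable algebraically closed subfield of $\overline K$. Embedding that subfield in $\mathbb C$ gives a subvariety $Z\subset\mathcal A_{\mathbb C}$ with the same Chern numbers and the same $\ell$-adic monodromy.

**Lemma 5.2.** *Suppose that $V$ is stable under prime-to-$p$ Hecke correspondences, and that $V'$ has positive dimension and is not contained in the supersingular locus. Then $Z$ is Hodge generic.*

*Proof.* Fix a prime $\ell\nmid pN$. By a theorem of Chai [Ch, §4], the hypotheses imply that the $\ell$-adic monodromy of a dense smooth open subset of $V'$ is Zariski dense in $G$.

Let $\mathcal Z'$ be the normalization of $\mathcal Z$, and let $M\subset G_{\mathbb Q_\ell}$ be the Zariski closure of the monodromy of $\mathcal Z'_{\overline K}$. It is normalized by the image of $\pi_1(\mathcal Z'_K)$. Since $\mathcal Z'$ is normal, this is also the image of $\pi_1(\mathcal Z')$. A finite cover of $V'$ maps to $\mathcal Z'$, so this image contains a Zariski dense subgroup of $G$. Hence $M$ is normal in $G$.

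A family of polarized complex abelian varieties with finite monodromy is isotrivial. As $\dim Z>0$, the group $M$ is infinite, and so $M=G$. A subvariety of a proper special subvariety cannot have Zariski dense monodromy. $\square$

**Proposition 5.3.** *Let $1\le i\le g$, and let $V\subset V_{g-i}$ be closed, of pure codimension $c\le\binom i2$ in $\mathcal A_k$. Suppose that $V$ is stable under prime-to-$p$ Hecke correspondences and is not contained in the supersingular locus. Then $V$ does not lift.*

*Proof.* Suppose that it does. By Lemma 5.2, we can choose $\mathcal Z$ in (5.1) with $Z$ Hodge generic. Consider the class
$$\beta=\lambda_i\lambda_{i+1}\cdots\lambda_g\cdot\lambda_1^{\binom i2-c},$$
which has degree $n-c=\dim Z$. On $\check D$ it corresponds to a linear section of $X_{\{i,\dots,g\}}$. It is thus a non-zero combination of Schubert classes with non-negative coefficients. Theorem C gives $\int_{\overline Z}\beta>0$.

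The closure of $\mathcal Z$ in $\overline{\mathcal A}_R$ is flat and proper, so $\beta$ has the same degree on its special fiber. Let $Y$ be a component of that fiber.

If $Y$ lies in the boundary, then $\beta\cap[Y]=0$ by Lemma 2.3(1).

Otherwise, $Y$ lies in the closure of $V_{g-i}$. For a semi-abelian variety, the semisimple rank of the $p$-th power map on the Lie algebra is the toric rank plus the $p$-rank of the abelian part. This number cannot increase under specialization. So the toric rank is at most $g-i$ everywhere on $Y$, and $\beta\cap[Y]=0$ by Lemma 2.3(2).

Hence $\beta$ has degree $0$ on the special fiber, a contradiction. $\square$

The proposition also applies to closures of Ekedahl–Oort strata that satisfy its hypotheses. One non-supersingular Newton stratum of codimension greater than $2$ escapes it, and needs a separate argument.

**Proposition 5.4.** *Let $g\ge5$, and let $V$ be the closed Newton stratum whose generic slopes are $0,\frac12,1$, with multiplicities $g-3,6,g-3$. Then $V$ does not lift.*

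*Proof.* The stratum has codimension $4$. Suppose that it lifts, and choose $\mathcal Z$ as in (5.1). By Lemma 5.2, $Z$ is Hodge generic.

Let $\mathcal O$ be the ring of integers of an imaginary quadratic field in which $p$ splits, and let $E$ be an elliptic curve with multiplication by $\mathcal O$. A unimodular Hermitian $\mathcal O$-lattice of signature $(1,4)$ defines a $4$-dimensional ball $B\subset D$. It parametrizes products $A'\times E^{g-5}$, where $A'$ is an abelian fivefold with an $\mathcal O$-action of signature $(1,4)$. We may assume that $o\in B$.

*Step 1: A Hecke translate of the ball meets $Z$.* Apply Proposition 3.3 to the compact dual $\check B\subset\check D$, and move the resulting point of transverse intersection to $o$ by an element of $G(\mathbb R)$. The variety $\check B$ is homogeneous under a subgroup of $G(\mathbb C)$. So the tangent spaces at $o$ of its translates through $o$ form a single $\mathrm{GL}_g(\mathbb C)$-orbit.

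Since $\mathrm U(g)$ is Zariski dense in $\mathrm{GL}_g(\mathbb C)$, some $G(\mathbb R)$-translate of $B$ meets $\pi^{-1}(Z)$ transversely. Since $G(\mathbb Z_{(p)})$ is dense in $G(\mathbb R)$, so does some $G(\mathbb Z_{(p)})$-translate.

The image of this translate in $\mathcal A$ is a special subvariety, and so is defined over $\overline{\mathbb Q}$. After a finite extension of $K$, we obtain a point $z\in\mathcal Z(K)$ whose abelian variety is prime-to-$p$ isogenous to some $A'\times E^{g-5}$. We may assume that $A'$ has semi-abelian reduction, and that $E$ has good reduction, which is ordinary.

*Step 2: The reduction of $A'$ is not good.* If it were, $z$ would specialize to a point of $V$. Since $p$ splits in $\mathcal O$, the $p$-divisible group of the reduction of $A'$ has a factor of height $5$ and dimension $1$. Its slopes, together with $g-5$ zeros coming from $E^{g-5}$, are $g$ slopes with sum $1$. But at each point of $V$, the $g$ smallest slopes have sum at least $3/2$.

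*Step 3: The reduction of $A'$ is not bad.* Its Lie algebra splits under $\mathcal O\otimes\mathbb Z_p$ into summands of ranks $1$ and $4$. The character group of a non-zero toric part is an $\mathcal O$-module, so the torus contributes to both summands. One factor of the $p$-divisible group of the abelian part is then étale, and the other is multiplicative by duality.

Thus the abelian part is ordinary, and the Hasse invariant does not vanish at the specialization of $z$ in $\mathcal A_k^*$. On the other hand, the closure of $\mathcal Z$ in $\mathcal A_R^*$ has special fiber of pure codimension $4$, and the boundary has codimension $g>4$. This special fiber therefore lies in the closure of $V$, where the Hasse invariant vanishes. This is a contradiction. $\square$

*Proof of Theorem B.* The closed Newton strata of codimension at most $2$ are $\mathcal A_k$, $V_{g-1}$ and $V_{g-2}$. The first lifts trivially, and we begin by lifting the other two.

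The Hasse invariant $h_1$ cuts out $V_{g-1}$. The complement $V_{g-1}\smallsetminus V_{g-2}$ is a single Ekedahl–Oort stratum. So its closure in $\mathcal A_k^*$ carries a generalized Hasse invariant $h_2$, a section of a positive power of $\det\mathbb E$ whose zero set in $V_{g-1}$ is $V_{g-2}$; see [Bo], [GK].

By Serre vanishing, suitable powers of $h_1$ and $h_2$ extend to sections $F_1$ and $F_2$ over $\mathcal A^*_{W(k)}$. The scheme $\mathcal A_{W(k)}$ is regular, and $p,F_1,F_2$ is a regular sequence along its zero locus for dimension reasons. So the zero scheme of $(F_1,F_2)$ is flat over $W(k)$ and lifts $V_{g-2}$. In the same way, the zero scheme of $F_1$ lifts $V_{g-1}$.

For $3\le i\le g$, the stratum $V_{g-i}$ has codimension $i\le\binom i2$, and it is not contained in the supersingular locus. Proposition 5.3 now completes the proof of (1).

For (2), let $V$ be a closed Newton stratum of generic $p$-rank $g-i$, with $i\ge3$. If $i=3$, then $V$ is either $V_{g-3}$ or the stratum of Proposition 5.4. If $i\ge4$, Oort's dimension formula [Oo] gives
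$$\operatorname{codim}V\le\binom{i+1}2-\Big\lfloor\frac{i^2}4\Big\rfloor\le\binom i2 .$$
So Proposition 5.3 applies, unless $V$ is the supersingular locus.

Finally, suppose that the supersingular locus lifts, and choose $\mathcal Z$ as in (5.1). The closure of $\mathcal Z$ in $\mathcal A^*_R$ is connected and proper over $R$, so its special fiber is connected. The part of this fiber inside $\mathcal A_k$ is non-empty, open and complete, and so is the whole fiber. Hence the closure misses the boundary, and $Z$ is complete of dimension $\lfloor g^2/4\rfloor$.

By [GMST, Theorem B], a complete subvariety of $\mathcal A_{\mathbb C}$ has dimension at most
$$\max\Big(g-1,\ \Big\lfloor\frac{\lfloor g/2\rfloor^2}{4}\Big\rfloor\Big).$$
This is less than $\lfloor g^2/4\rfloor$ for $g\ge4$, which finishes the proof. $\square$
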